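\documentclass[12pt]{amsart}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\N}{\mathbb N}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\D}{\mathbb D}
\newcommand{\C}{\mathcal C}
\newcommand{\e}{\varepsilon}
\newcommand{\vp}{\varphi}

\begin{document}

\title{UMD spaces and the extension of $C(K)$-valued operators}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
A Banach space $X$ has the $\C$-extension property if every operator from a subspace of $X$ into a space $C(K)$ extends to $X$. We prove that all separable UMD spaces have this property. In particular $L_p$ has it for $1<p<\infty$, which solves a problem of Johnson and Zippin. Conversely, if $X$ is separable and $L_p(X)$ has the property, then $X$ is UMD. The optimal extension constant of $L_p(X)$ is exactly the supremum of the norms of its martingale projections. Separability is essential: for $p\ne2$, a space $L_p(\mu)$ has the property if and only if its restriction to each set of finite measure is separable.
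\end{abstract}

\maketitle

\section*{Introduction}

Let $Y$ be a subspace of a Banach space $X$ and let $K$ be compact. To ensure that the operators $Y\to C(K)$ extend to $X$, one can restrict either $K$ or $X$. Avil\'es, Cabello S\'anchez, Castillo, Gonz\'alez and Moreno \cite{accgm} take the first route. They show that norm preserving extensions exist for all $X$ of density less than an uncountable cardinal $\aleph$ precisely when $K$ is an $F_\aleph$-space. They also identify these compacta as the ones that are projective for affine surjections between compact convex sets of weight less than $\aleph$. No infinite metrizable compactum qualifies. Allowing larger norms helps little, because $c_0$ is, up to isomorphism, the only infinite dimensional separable space that is separably injective \cite{z77}. A theorem that covers $C[0,1]$ must therefore restrict $X$.

\begin{definition}
A Banach space $X$ has the \emph{$\C$-extension property} if, for every subspace $Y\subset X$ and every compact $K$, each operator $T:Y\to C(K)$ has an extension $\tilde T:X\to C(K)$. If one can always achieve $\|\tilde T\|\le\lambda\|T\|$, we speak of the \emph{$(\lambda,\C)$-extension property}.
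\end{definition}

Lindenstrauss and Pe\l czy\'nski \cite{lp} proved that $c_0$ has this property, and Zippin \cite{z91} did the same for $\ell_p$, $1<p<\infty$. In both cases every $\lambda>1$ works. Johnson and Zippin treated $c_0(\Gamma)$ in \cite{jz89} and the weak* closed subspaces of $\ell_1$ in \cite{jz95}. In the latter paper they observed that the almost isometric statement fails in $L_p$ for $p\neq2$, and they asked whether $L_p$ has the $\C$-extension property for $1<p<\infty$. The question is taken up again in \cite{zsurvey,k07}.

The closest earlier work is Kalton's. In \cite{k07} he characterized the separable spaces with the almost isometric property and found new examples, among them suitably renormed Orlicz sequence spaces with separable dual. In \cite{k08} he showed that superreflexivity does not imply the $\C$-extension property. There he also obtained extensions from copies of $\ell_p$ inside UMD spaces having an unconditional finite dimensional decomposition. See \cite{book} for an account of the subject. As far as we know, the problem for general subspaces of $L_p$ has remained open.

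\medskip

The paper is organized as follows. Section~\ref{pre} collects the tools and defines the martingale constant $\gamma_p(X)$, which is finite exactly when $X$ is UMD. In Section~\ref{sel} we show that a certain convex--concave function on $X^*\times X^*$ produces extensions from all subspaces of $X$. In Section~\ref{umd} we note that Burkholder's function is of this kind. This gives the main result, Theorem~\ref{main}: \emph{every separable UMD space $X$ has the $(\lambda,\C)$-extension property for all $\lambda>\gamma_p(X)$}. No basis or approximation property is assumed. In particular, the question of Johnson and Zippin has an affirmative answer.

Section~\ref{conv} contains the converse, Theorem~\ref{sharp}: \emph{for separable $X$, the space $L_p(X)$ has the $\C$-extension property if and only if $X$ is UMD, and its optimal extension constant equals $\gamma_p(X)$}. Thus UMD is characterized by a Hahn--Banach type property. In Section~\ref{nonsep} we determine all the spaces $L_p(\mu)$, $1<p<\infty$, that have the property (Theorem~\ref{measure}). It turns out that the main theorem already fails at density $\aleph_1$. Some questions are listed at the end.

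Here is the heuristic reason why martingales appear. We have to extend the functionals on $Y$ in a weak* continuous way. When a functional undergoes a weak* small perturbation, its norm preserving extension changes by a weak* small term plus a jump in $Y^\perp$. Under repeated perturbations the two kinds of terms behave like alternate differences of a martingale, and deleting the jumps is a martingale transform. Burkholder's functions have been used in a related spirit, as potentials for online learning, in \cite{frs}.

\section{Preliminaries}\label{pre}

\subsection{Notations, conventions}
Banach spaces are real, subspaces are closed, and compact spaces are Hausdorff. Dual balls always carry the weak* topology. Throughout, $1<p<\infty$ and $q$ is the conjugate exponent. We write $L_p(X)$ for the Bochner space over $[0,1]$. The $\C$-extension property clearly passes to subspaces.

\subsection{Selectors}
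A \emph{$\lambda$-selector} for $Y\subset X$ is a continuous map $\omega:B_{Y^*}\to\lambda B_{X^*}$ such that $\omega(\vp)|_Y=\vp$ for all $\vp$. The following criterion is due to Zippin \cite{z91}.

\begin{lemma}\label{zippin}
If $Y\subset X$ has a $\lambda$-selector, then every $T:Y\to C(K)$ has an extension of norm at most $\lambda\|T\|$. Conversely, if the evaluation operator $Y\to C(B_{Y^*})$ has an extension of norm at most $\lambda$, then there is a $\lambda$-selector.
\end{lemma}

\begin{proof}
If $\|T\|=1$, put $\tilde Tx(k)=\langle\omega(T^*\delta_k),x\rangle$. If $S$ extends the evaluation operator, put $\omega(\vp)=S^*\delta_\vp$.
\end{proof}

We shall use two classical theorems.

\emph{The minimax theorem} \cite{sion}. Let $A$ and $B$ be nonempty compact convex sets in locally convex spaces. Suppose $F:A\times B\to\R$ is convex and lower semicontinuous in the first variable, and concave and upper semicontinuous in the second. Then $\min_A\max_BF=\max_B\min_AF$.

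\emph{Michael's selection theorem} \cite{michael}. Let $M$ be a metric space, and let $\Psi$ assign to each point of $M$ a nonempty convex subset of a Banach space. Suppose $\Psi$ is lower semicontinuous, that is, $\{m:\Psi(m)\cap U\ne\varnothing\}$ is open whenever $U$ is. Then there is a continuous map $\omega$ with $\omega(m)\in\overline{\Psi(m)}$ for all $m$. This theorem was applied to extension problems by Zippin \cite{z99}.

\subsection{Dyadic martingales}\label{mart}
Give $\D_n=\{-1,1\}^n$ the uniform probability. For $f:\D_n\to X$, let $E_kf$ be the average of $f$ over all variables after the $k$-th. Put $D_0=E_0$ and $D_k=E_k-E_{k-1}$ for $k\geq1$. Thus, for $k\geq1$, the function $D_kf$ is the $k$-th variable times a function of the preceding ones. With $D_A=\sum_{k\in A}D_k$, define
\[
\gamma_p(X)=\sup\big\{\|D_A\|_{L_p(\D_n;X)\to L_p(\D_n;X)}:\ n\in\N,\ A\subset\{0,\dots,n\}\big\}.
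\]
The space $X$ is \emph{UMD} if $\gamma_p(X)<\infty$. The customary UMD constant $\beta_p(X)$ is obtained by using $2D_A-I$ in place of $D_A$, so
\begin{equation}\label{beta}
\tfrac12(\beta_p(X)-1)\le\gamma_p(X)\le\tfrac12(\beta_p(X)+1).
\end{equation}
It is well known that general martingales give the same $\beta_p(X)$ as dyadic ones, that its finiteness does not depend on $p$, and that UMD spaces are reflexive \cite[Chapter 4]{hnvw}. The constant $\gamma_p$ does not increase on subspaces. Duality and Fubini's theorem give
\begin{equation}\label{dual}
\gamma_q(X^*)=\gamma_p(X),\qquad \gamma_p(L_p(\mu;X))\le\gamma_p(X).
\end{equation}

Two changes of variables will be useful.
\begin{itemize}
\item[(i)] Multiply $f$ by a new sign, placed in the first position, and shift $A$ by one. The norms of $f$ and $D_Af$ are unchanged, and the new function has mean zero.
\item[(ii)] Suppose $\E f=0$. Move the $k$-th variable to position $2k$ if $k\in A$, and to position $2k-1$ otherwise, filling the other positions with idle variables. The joint distribution of $(f,D_Af)$ is unchanged if $A$ is replaced by the set of positive even indices. More idle variables can be appended at will.
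\end{itemize}
In particular, $\gamma_p(X)$ can be computed using only functions of mean zero and the set of positive even indices.

\section{A selection principle}\label{sel}

\begin{definition}
Let $s,\gamma\ge1$. A function $F:X^*\times X^*\to\R$ is an \emph{$(s,\gamma)$-potential} for $X$ if the following hold for all $u,v\in X^*$.
\begin{itemize}
\item[(a)] $F(\cdot,v)$ is convex and weak* lower semicontinuous.
\item[(b)] $F(u,\cdot)$ is concave and weak* upper semicontinuous.
\item[(c)] $\limsup_nF(u+h_n,v+h_n)\le F(u,v)$ for every weak* null sequence $(h_n)$.
\item[(d)] $F(v,v)\le0$ and $F(u,v)\ge\|u\|^s-\gamma^s\|v\|^s$.
\end{itemize}
\end{definition}

\begin{theorem}\label{principle}
Let $X$ be a separable space with an $(s,\gamma)$-potential, and let $\lambda>\gamma$. Then every subspace $Y\subset X$ has a $\lambda$-selector $\omega$. Moreover, $\omega$ can be chosen with $\|\omega(\vp)\|\le\lambda\|\vp\|$ for all $\vp\in B_{Y^*}$.
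\end{theorem}

\begin{proof}
Put $\e=\lambda^s-\gamma^s$. For $\vp\in B_{Y^*}$, the set
\[
H(\vp)=\{v\in B_{X^*}:v|_Y=\vp\}
\]
is nonempty, convex and compact. If $u\in X^*$ and $\vp=u|_Y$ lies in $B_{Y^*}$, let
\[
G(u)=\max_{v\in H(\vp)}F(u,v).
\]
By (a), $G$ is convex on the set of extensions of each fixed $\vp$. Taking $v\in H(\vp)$ with $\|v\|=\|\vp\|$, we get from (d) that
\begin{equation}\label{coercive}
\|u\|^s\le G(u)+\gamma^s\|\vp\|^s.
\end{equation}
The minimax theorem and (d) give
\begin{equation}\label{nonempty}
\min_{u\in H(\vp)}G(u)=\max_{v\in H(\vp)}\ \min_{u\in H(\vp)}F(u,v)\le\sup_{v\in H(\vp)}F(v,v)\le0.
\end{equation}
For $\vp=0$, inequality \eqref{coercive} forces the minimizer to be $0$. Hence $G(0)\le0$.

Define $\Psi(0)=\{0\}$ and, for $\vp\ne0$,
\[
\Psi(\vp)=\{u\in X^*:\ u|_Y=\vp,\ G(u)<\e\|\vp\|^s\}.
\]
These sets are convex. They are nonempty by \eqref{nonempty}, and $\Psi(\vp)\subset\lambda\|\vp\|B_{X^*}$ by \eqref{coercive}.

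\medskip

{\sc Claim.} Suppose that $\vp_n\to\vp$ in $B_{Y^*}$, that $u\in\Psi(\vp)$, and that $V$ is a weak* closed convex weak* neighborhood of $u$. Then $\Psi(\vp_n)$ meets $V$ for all large $n$.

\medskip

{\sc Proof of the Claim.} If not, after passing to a subsequence we have $\Psi(\vp_n)\cap V=\varnothing$ for all $n$, and $\|\vp_n\|$ converges to some $t\ge\|\vp\|$. If $t=0$, then $u=0$ and $\Psi(\vp_n)\subset V$ for large $n$, which is impossible. So $t>0$, and we may assume that every $\vp_n$ is nonzero. Notice that
\[
G(u)<\e t^s.
\]
For $\vp\ne0$ this follows from the definition of $\Psi$, and for $\vp=0$ from $G(0)\le0$.

Consider the compact convex sets
\[
A_n=\{w\in V:\ w|_Y=\vp_n,\ \|w\|\le\|u\|+2\}.
\]
Since $A_n$ misses $\Psi(\vp_n)$, we have $G\ge\e\|\vp_n\|^s$ on $A_n$. The minimax theorem on $A_n\times H(\vp_n)$ provides $v_n\in H(\vp_n)$ such that
\begin{equation}\label{witness}
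F(w,v_n)\ge\e\|\vp_n\|^s\qquad\text{for all }w\in A_n.
\end{equation}
(If $A_n$ is empty, any $v_n\in H(\vp_n)$ will do.) Passing to a further subsequence, $v_n$ converges weak* to some $v$, and necessarily $v\in H(\vp)$.

Put $h_n=v_n-v$. This sequence is weak* null, $\|h_n\|\le2$, and $(u+h_n)|_Y=\vp_n$. Hence $u+h_n\in A_n$ for large $n$. Now \eqref{witness} and (c) yield
\[
\e t^s\le\limsup_nF(u+h_n,v+h_n)\le F(u,v)\le G(u)<\e t^s.
\]
This contradiction proves the Claim.

\medskip

Let $(x_j)$ be dense in $B_X$. The map $Ju=(2^{-j}\langle u,x_j\rangle)_j$ is an affine homeomorphism of $\lambda B_{X^*}$ onto a norm compact subset of $\ell_2$. Since $B_{Y^*}$ is metrizable, the Claim says that $J\Psi$ is lower semicontinuous. Michael's theorem gives a continuous map $\omega:B_{Y^*}\to\lambda B_{X^*}$ such that $\omega(\vp)$ belongs to the weak* closure of $\Psi(\vp)$. Every element of this closure extends $\vp$ and has norm at most $\lambda\|\vp\|$.
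\end{proof}

\begin{remark}
Let $X=c_0$ and $s=1$, or let $X=\ell_p$ and $s=q$. Then $\|u+h_n\|^s-\|h_n\|^s\to\|u\|^s$ for every weak* null sequence $(h_n)$ in $X^*$. So $F(u,v)=\|u\|^s-\|v\|^s$ is an $(s,1)$-potential, and Theorem~\ref{principle} contains the results of \cite{lp} and \cite{z91} quoted in the Introduction.
\end{remark}

\section{UMD spaces}\label{umd}

The function in the next lemma and the splicing argument in its proof are Burkholder's \cite{b81,b84}; for multipliers in $\{0,1\}$ see also \cite{choi}. What matters here is that concavity along the diagonal implies condition (c).

\begin{lemma}\label{burk}
Every nonzero UMD space $X$ has a $(q,\gamma_p(X))$-potential.
\end{lemma}

\begin{proof}
Write $\gamma=\gamma_p(X)=\gamma_q(X^*)$. For $u,v\in X^*$ set
\[
F(u,v)=\sup\big\{\E\|u+D_Af\|^q-\gamma^q\,\E\|v+f\|^q\big\}.
\]
The supremum is over all $n$, all $A\subset\{1,\dots,n\}$, and all $f:\D_n\to X^*$ of mean zero. For the moment we allow the value $+\infty$.

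Taking $f=0$ gives $F(u,v)\ge\|u\|^q-\gamma^q\|v\|^q$. Since $v+D_Af=D_{A\cup\{0\}}(v+f)$, we also have $F(v,v)\le0$. This is (d). Being a supremum of continuous convex functions, $F(\cdot,v)$ is convex and weakly lower semicontinuous. As $X$ is reflexive, this is (a).

Next we show that, for $\theta\in\{0,1\}$ and $h\in X^*$,
\begin{equation}\label{mid}
F(u,v)\ge\tfrac12F(u+\theta h,v+h)+\tfrac12F(u-\theta h,v-h).
\end{equation}
Take competitors $f_{1}$ and $f_{-1}$ for the two suprema on the right. By Subsection~\ref{mart}(ii), we may assume that they have the same $n$ and the same $A$. Define a function of mean zero on $\D_{n+1}$ by
\[
f(\sigma,\eta)=\sigma h+f_\sigma(\eta)\qquad(\sigma=\pm1,\ \eta\in\D_n).
\]
Let $A'=A+1$ if $\theta=0$, and $A'=\{1\}\cup(A+1)$ if $\theta=1$. Then
\[
D_{A'}f(\sigma,\eta)=\sigma\theta h+D_Af_\sigma(\eta).
\]
Using $(f,A')$ as a competitor for $F(u,v)$ proves \eqref{mid}.

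Apply \eqref{mid} at the point $(u,u)$ with $\theta=0$ and $h=v-u$. Together with (d), it gives
\[
F(u,v)\le-F(u,2u-v)\le\gamma^q\|2u-v\|^q.
\]
So $F$ is finite, and it is bounded on bounded sets. By \eqref{mid}, the functions $h\mapsto F(u,v+h)$ and $h\mapsto F(u+h,v+h)$ are midpoint concave. Being locally bounded, they are concave and norm continuous, and hence weakly upper semicontinuous. By reflexivity, this gives (b) and (c).
\end{proof}

\begin{theorem}\label{main}
Let $X$ be a UMD space, $Y$ a subspace of $X$, and $\lambda>\gamma_p(X)$. Every operator $T:Y\to C(K)$ with separable range has an extension to $X$ of norm at most $\lambda\|T\|$. In particular, every separable UMD space has the $(\lambda,\C)$-extension property.
\end{theorem}

\begin{proof}
For separable $X$, combine Lemma~\ref{burk}, Theorem~\ref{principle} and Lemma~\ref{zippin}.

In general, assume $\|T\|=1$. Choose points $k_j\in K$ such that $\|f\|=\sup_j|f(k_j)|$ for all $f\in T(Y)$, and extend $T^*\delta_{k_j}$ to $u_j\in B_{X^*}$. Let $X_1=X/\bigcap_j\ker u_j$, with quotient map $\pi$. By reflexivity, $X_1^*$ is the closed span of the $u_j$. So $X_1$ is separable, and $\gamma_p(X_1)\le\gamma_p(X)$ by \eqref{dual}. For $y\in Y$ we have
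\[
\|Ty\|=\sup_j|\langle u_j,y\rangle|\le\|\pi y\|.
\]
Hence $T=T_1\pi|_Y$ for a contraction $T_1$ defined on the closure of $\pi(Y)$. Extend $T_1$ to $X_1$ and compose with $\pi$.
\end{proof}

Burkholder \cite{b84} proved that $\beta_p(\R)=p^*-1$, where $p^*=\max(p,q)$. In view of \eqref{beta} and \eqref{dual}, we obtain the solution to the problem of Johnson and Zippin.

\begin{corollary}
Let $1<p<\infty$ and $\e>0$. Every operator $T$ from a subspace of $L_p$ into a space $C(K)$ has an extension to $L_p$ of norm at most $(p^*/2+\e)\|T\|$.
\end{corollary}

Theorem~\ref{main} also applies to the Schatten classes $S_p$, to the mixed norm spaces $L_p(L_r)$ with $1<r<\infty$, and to all quotients and finite direct sums of such spaces; see \cite{hnvw} for their UMD property.

\section{Bochner spaces and the optimal constant}\label{conv}

\begin{theorem}\label{sharp}
Let $X\ne0$ be separable and $1<p<\infty$. Then $L_p(X)$ has the $\C$-extension property if and only if $X$ is UMD. In that case
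\[
\inf\{\lambda:\ L_p(X)\text{ has the $(\lambda,\C)$-extension property}\}=\gamma_p(X).
\]
\end{theorem}

\begin{proof}
Theorem~\ref{main} and \eqref{dual} give the ``if'' part and the upper estimate. By Lemma~\ref{zippin}, it remains to exhibit one subspace of $L_p(X)$ for which every $\lambda$-selector has $\lambda\ge\gamma_p(X)$.

Realize $L_p(X)$ as $W=L_p(\Omega;X)$, where $\Omega=\{-1,1\}^{\N\times\N}$ has the product probability and coordinate functions $r_{k,i}$. Call a function on $\Omega$ \emph{$k$-simple} if it depends only on finitely many of the coordinates $r_{j,i}$ with $j<k$. Let $Y\subset W$ be the closed span of the functions
\[
r_{k,i}\,\psi\qquad(k\text{ even},\ i\in\N,\ \psi:\Omega\to X\text{ $k$-simple}).
\]
Suppose that $\omega$ is a $\lambda$-selector for $Y\subset W$.

Fix $g:\D_n\to X$ with $\E g=0$ and $\|g\|_p\le1$, and let $A$ be the set of even indices in $\{1,\dots,n\}$. By Subsection~\ref{mart}, it suffices to prove that $\|D_Ag\|_p\le\lambda$. Choose $h:\D_n\to X^*$ with $\|h\|_q=1$ and $\E\langle h,D_Ag\rangle=\|D_Ag\|_p$.

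Consider parameters $a=(a_1,\dots,a_n)$, where $a_k\in\{-1,1\}$ for odd $k$ and $a_k\in\N$ for even $k$. Put
\[
\theta_k^a=a_kr_{k,1}\quad(k\text{ odd}),\qquad \theta_k^a=r_{k,a_k}\quad(k\text{ even}).
\]
These are independent symmetric signs. So, for any function $f$ on $\D_n$, the function $f^a=f(\theta_1^a,\dots,\theta_n^a)$ on $\Omega$ has the same distribution as $f$. Regard $(E_kh)^a$ as a functional on $W$ and set
\[
\vp_k^a=(E_kh)^a|_Y\in B_{Y^*}\qquad(0\le k\le n).
\]
This functional depends only on $a_1,\dots,a_k$. We need two facts.

\begin{itemize}
\item[(1)] \emph{If $k$ is odd, then $\vp_k^a=\vp_{k-1}^a$.} Indeed, $(D_kh)^a=r_{k,1}\chi$ with $\chi$ a $k$-simple function. Its pairing with a generator $r_{j,i}\psi$ of $Y$ vanishes. To see this, integrate first in $r_{j,i}$ if $j>k$, and in $r_{k,1}$ if $j<k$.
\item[(2)] \emph{If $k$ is even, then $\vp_k^a\to\vp_{k-1}^a$ weak* as $a_k\to\infty$, the other parameters being fixed.} Indeed, $(D_kh)^a=r_{k,a_k}\chi$ with $\chi$ a fixed $k$-simple function. This sequence is bounded, and it eventually annihilates each function depending on finitely many coordinates.
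\end{itemize}

For a bounded real function of the parameters, let $\Lambda_k$ denote the average over $a_k$ if $k$ is odd, and the limit in $a_k$ along a fixed free ultrafilter if $k$ is even. Then $\Lambda=\Lambda_1\cdots\Lambda_n$, where $\Lambda_n$ acts first, is a positive linear functional with $\Lambda1=1$. By (1), (2) and the continuity of $\omega$,
\begin{equation}\label{step}
\Lambda_j\langle\omega(\vp_j^a),x\rangle=\langle\omega(\vp_{j-1}^a),x\rangle
\end{equation}
whenever $x\in W$ does not depend on $a_j$.

Let $k$ be odd. Then $(D_kg)^a=a_kx^a$, where $x^a\in W$ depends only on $a_1,\dots,a_{k-1}$. Apply \eqref{step} for $j=n,\dots,k+1$, and then use (1):
\[
\Lambda_k\cdots\Lambda_n\langle\omega(\vp_n^a),(D_kg)^a\rangle
=\Lambda_k\big(a_k\langle\omega(\vp_{k-1}^a),x^a\rangle\big)=0.
\]
On the other hand, $(D_Ag)^a$ belongs to $Y$. Therefore, for every $a$,
\[
\langle\omega(\vp_n^a),(D_Ag)^a\rangle=\langle\vp_n^a,(D_Ag)^a\rangle=\E\langle h,D_Ag\rangle=\|D_Ag\|_p.
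\]
Since $g$ is the sum of $D_Ag$ and the odd differences, we conclude that
\[
\|D_Ag\|_p=\Lambda\langle\omega(\vp_n^a),g^a\rangle\le\lambda.\qedhere
\]
\end{proof}

\begin{corollary}
The optimal $\C$-extension constant of $L_p$ is $\gamma_p(\R)$. It lies between $p^*/2-1$ and $p^*/2$.
\end{corollary}

The number $\gamma_p(\R)$ is the sharp constant for martingale transforms with multipliers in $\{0,1\}$, studied by Choi \cite{choi}.

\begin{remark}
Pisier \cite{pisier} and Bourgain \cite{bourgain} constructed superreflexive spaces $X$ that are not UMD. For any separable space of this kind, $L_2(X)$ is superreflexive and fails the $\C$-extension property. This gives another proof of Kalton's result \cite{k08} that such spaces exist.
\end{remark}

\section{Nonseparable $L_p$-spaces}\label{nonsep}

We now show that the separability of the range cannot be dropped from Theorem~\ref{main}, and we determine when it can be dropped for $L_p$-spaces. The decomposition into countable blocks used below follows the method of \cite{jz89} for $c_0(\Gamma)$.

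\begin{theorem}\label{measure}
Let $1<p<\infty$, $p\ne2$, and let $\mu$ be a measure. The following are equivalent:
\begin{itemize}
\item[(a)] $L_p(\mu|_E)$ is separable whenever $\mu(E)<\infty$.
\item[(b)] $L_p(\mu)$ has the $(\lambda,\C)$-extension property for every $\lambda>\gamma_p(\R)$.
\item[(c)] $L_p(\mu)$ has the $\C$-extension property.
\end{itemize}
\end{theorem}

\begin{proof}
$(a)\Rightarrow(b)$. Using a maximal family of essentially disjoint sets of finite positive measure, write $L_p(\mu)=(\bigoplus_{i\in\Gamma}W_i)_p$ with each $W_i$ a separable $L_p$-space. For $\Delta\subset\Gamma$, let $P_\Delta$ be the coordinate projection. Fix a subspace $Y$, and call $\Delta$ \emph{reducing} if $P_\Delta Y\subset Y$.

Each $i\in\Gamma$ lies in a countable reducing set. To see this, start with $\Delta_1=\{i\}$. Given a countable $\Delta_n$, choose a countable set $S_n\subset B_Y$ such that $P_{\Delta_n}S_n$ is dense in $P_{\Delta_n}B_Y$. Let $\Delta_{n+1}$ be the union of $\Delta_n$ and the supports of the members of $S_n$, and put $\Delta=\bigcup_n\Delta_n$. For $y\in B_Y$, pick $y_n\in S_n$ with $\|P_{\Delta_n}(y_n-y)\|<1/n$. The sequence $(y_n)$ is bounded and converges coordinatewise to $P_\Delta y$. So it converges weakly, and $P_\Delta y\in Y$.

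Reducing sets are closed under differences and arbitrary unions. We can therefore partition $\Gamma$ into countable reducing sets $\Gamma_\alpha$. Then $Y=(\bigoplus_\alpha Y_\alpha)_p$, where $Y_\alpha=P_{\Gamma_\alpha}Y$ is a subspace of the separable space $P_{\Gamma_\alpha}L_p(\mu)$. By Lemma~\ref{burk} and Theorem~\ref{principle}, these inclusions have selectors with $\|\omega_\alpha(\vp)\|\le\lambda\|\vp\|$. Put
\[
\omega(\vp)=\big(\omega_\alpha(\vp|_{Y_\alpha})\big)_\alpha\qquad(\vp\in B_{Y^*}).
\]
Since $\|\vp\|^q=\sum_\alpha\|\vp|_{Y_\alpha}\|^q$, this is an extension of $\vp$ of norm at most $\lambda$. The map $\omega$ is bounded and weak* continuous in each coordinate, so it is a $\lambda$-selector.

\medskip

$(b)\Rightarrow(c)$ is trivial.

\medskip

$(c)\Rightarrow(a)$. Suppose that (a) fails. By Maharam's theorem \cite{maharam}, $L_p(\mu)$ contains an isometric copy of $L_p(\{-1,1\}^{\omega_1})$, and hence one of
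\[
W=\ell_p\big(L_p(\Omega)\big),\qquad\Omega=\{-1,1\}^{[\N]^2\times\omega_1}.
\]
Here $[\N]^2$ is the set of edges of the complete graph on $\N$. Write $r_{\tau,\alpha}$ for the coordinate functions of $\Omega$, and $e_j$ for the unit vectors of $\ell_p$ or $\ell_q$. Let $Y$ be the closed span of the vectors
\[
y_{\tau,\alpha}=(e_j+e_{j'})\otimes r_{\tau,\alpha}\qquad(\tau=\{j,j'\},\ \alpha<\omega_1).
\]
For either endpoint $j$ of $\tau$, the functional $e_j\otimes r_{\tau,\alpha}\in W^*$ restricts to the same $\vp_{\tau,\alpha}\in B_{Y^*}$. These restrictions are biorthogonal to the vectors $y_{\tau,\alpha}$. Suppose that $Y\subset W$ has a $\lambda$-selector $\omega$.

Fix $k\in\N$, put $b=k^{-1/\max(q,2)}$, and let $\mathcal E$ be the set of edges contained in $\{1,\dots,2k+1\}$. Since $\langle\omega(b\vp_{\tau,\alpha}),y_{\tau,\alpha}\rangle=b$, there is an endpoint $j(\tau,\alpha)$ of $\tau$ with
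\[
\langle\omega(b\vp_{\tau,\alpha}),e_{j(\tau,\alpha)}\otimes r_{\tau,\alpha}\rangle\ge b/2.
\]
The topology of $B_{Y^*}$ is that of pointwise convergence on the generators of $Y$. So, by continuity, each $\alpha$ has a finite set $\Phi(\alpha)\subset\omega_1$ with the following property. If $\tau\in\mathcal E$, and if $\vp\in B_{Y^*}$ agrees with $b\vp_{\tau,\alpha}$ on all $y_{\sigma,\beta}$ with $\beta\in\Phi(\alpha)$, then
\begin{equation}\label{local}
\langle\omega(\vp),e_{j(\tau,\alpha)}\otimes r_{\tau,\alpha}\rangle\ge b/3.
\end{equation}

As $\omega_1$ is uncountable, there is $m$ such that $|\Phi(\alpha)|\le m$ for infinitely many $\alpha$. Take $N$ such ordinals, and join two of them if one belongs to the set $\Phi$ of the other. This graph has at most $mN$ edges, so it has an independent set of size at least $N/(2m+1)$. Taking $N$ large, we find ordinals $\alpha_\tau$, for $\tau\in\mathcal E$, such that $\alpha_\sigma\notin\Phi(\alpha_\tau)$ whenever $\sigma\ne\tau$.

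Call $j_\tau=j(\tau,\alpha_\tau)$ the \emph{head} of $\tau$, and its other endpoint $j'_\tau$ the \emph{tail}. Abbreviate $r_\tau=r_{\tau,\alpha_\tau}$. For a set $S$ of $k$ edges of $\mathcal E$, put
\[
\vp_S=b\sum_{\tau\in S}\vp_{\tau,\alpha_\tau},\qquad
u_S=b\sum_{\tau\in S}e_{j'_\tau}\otimes r_\tau,\qquad
x_S=\sum_{\tau\in S}e_{j_\tau}\otimes r_\tau.
\]
The functional $u_S\in W^*$ extends $\vp_S$. If $\|u_S\|\le1$, then \eqref{local} applies to $\vp_S$ for each $\tau\in S$, with $\alpha=\alpha_\tau$. Summing, we get
\[
kb/3\le\langle\omega(\vp_S),x_S\rangle\le\lambda\|x_S\|.
\]

There are $k(2k+1)$ edges on $2k+1$ vertices. So some vertex is the head of at least $k$ edges, and some vertex is the tail of at least $k$ edges.
\begin{itemize}
\item If $p<2$, take $S$ with a common head. The tails are distinct, so $\|u_S\|=bk^{1/q}=1$, while $\|x_S\|=\|\sum_Sr_\tau\|_p\le k^{1/2}$.
\item If $p>2$, take $S$ with a common tail. Then $\|u_S\|=b\|\sum_Sr_\tau\|_q\le bk^{1/2}=1$. The heads are distinct, so $\|x_S\|=k^{1/p}$.
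\end{itemize}
In both cases $\lambda\ge\frac13k^{|1/2-1/p|}$, which is false for large $k$. By Lemma~\ref{zippin}, $W$ fails the $\C$-extension property, and so does $L_p(\mu)$.
\end{proof}

\section{Open problems}

\noindent(1) Is the infimum in Theorem~\ref{sharp} attained?

\smallskip

\noindent(2) Does every separable space with the $\C$-extension property have an $(s,\gamma)$-potential for some $s$ and $\gamma$? By Lemma~\ref{burk} and Theorem~\ref{sharp}, this is so for the spaces $L_p(X)$.

\smallskip

\noindent(3) If two separable spaces have the $\C$-extension property, does their direct sum have it?

\smallskip

\noindent(4) Characterize the nonseparable UMD spaces with the $\C$-extension property.

\end{document}
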